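\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\title{Uniformly separated subsets of $\mathbb C^n$ are tame}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mcf}{\mathcal{F}}
\newcommand{\mca}{\mathcal{A}}
\newcommand{\mcp}{\mathcal{P}}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\card}{card}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newenvironment{pf}
  {\noindent\textbf{Proof :}}
  {\hfill $\blacksquare$\par\medskip}

\begin{document}

\begin{abstract}
We prove that an infinite subset of $\C^n$, $n\geq 2$, having $O(T^{2n})$ points in the ball of radius $T$ is tame. This answers a question of Rosay and Rudin on uniformly separated sets. We also construct an unavoidable set which exceeds this growth only by a power of $\log T$.
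\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}
Let $n\geq 2$. An infinite discrete set $E\subset\C^n$ is called \emph{tame} if some holomorphic automorphism $\Phi$ of $\C^n$ maps $E$ onto the progression $\{(k,0,\dots,0);\ k\geq 1\}$. It is \emph{very tame} if $\Phi$ can be chosen with complex Jacobian $J\Phi\equiv1$. Here, discrete means that the counting function
$$N_E(T)=\card\{v\in E;\ |v|\leq T\}$$
is finite for every $T$. These notions go back to Rosay and Rudin, 1988 \cite{RR}. Their role in the study of automorphisms and in Oka theory is described in \cite{FORST}.

A holomorphic map $F:\C^n\to\C^n$ is \emph{nondegenerate} if $JF\not\equiv0$, and a set is \emph{unavoidable} if it meets the range of every nondegenerate map. A tame set is never unavoidable, because the map $(z_1,\dots,z_{n-1},e^{z_n})$ omits the progression above. So the following result of \cite{RR} (see also Gruman \cite{GRUMAN}) shows that some discrete sets are not tame.
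\begin{thm}\label{THMRR}
There exist discrete unavoidable sets in $\C^n$.
\end{thm}
The sets built in \cite{RR} become very dense near infinity. Among the open problems which end their paper, Rosay and Rudin ask whether this is necessary:
\begin{quote}
Is an infinite subset of $\C^n$ tame as soon as its points are at mutual distances at least 1?
\end{quote}
Lattices are tame, by the work of Buzzard and Lu \cite{BL} (see also \cite{BUZZARD}). For sets without any structure, the best result that we know is due to Winkelmann \cite{WINK}:
\begin{thm}\label{THMWINK}
An infinite set $E\subset\C^n$ such that $\sum_{v\in E}(1+|v|)^{-(2n-2)}<+\infty$ is tame.
\end{thm}
This condition forces $N_E(T)=o(T^{2n-2})$, whereas a uniformly separated set may have about $T^{2n}$ points in the ball of radius $T$.

We will answer the question positively, and show that the critical exponent of growth is exactly $2n$. Our method has points in common with Bayart's construction \cite{BAYART} of common hypercyclic vectors for composition operators. That construction starts from a result of Abakumov and Gordon \cite{AG}, whose additive form in \cite{BAYART} contains the following statement.
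\begin{thm}\label{THMAG}
There are positive integers $M_k$ and real numbers $X_k$, with $X_{k+1}-X_k\to+\infty$, such that $\liminf_k|M_ka-X_k|=0$ for every $a>0$.
\end{thm}
Thus a single thin set serves uncountably many parameters, because each of its points serves a whole cell of the parameter space. Bayart then uses successive Runge approximations to plant a prescribed block near each point of this set, at a negligible cost for the other blocks. We borrow the idea of one thin set serving uncountably many parameters, and our blocks resemble Bayart's, but we do not need theorem \ref{THMAG} itself.

In section 1, we plant Runge blocks to build a shear, and we prove that $N_E(T)=O(T^{2n})$ implies that $E$ is very tame (theorem \ref{THMTAME}). In section 2, the parameter $a$ is replaced by an arbitrary nondegenerate map. We obtain an unavoidable set with $N_E(T)=O\big(T^{2n}(\log T)^{4n+4}\big)$ (theorem \ref{THMUNAVOID}). Section 3 discusses the logarithmic gap between these two results.

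Throughout, $\B_d$ is the open Euclidean unit ball of $\C^d$, and a point of $\C^n$ is written $z=(z',z_n)\in\C^{n-1}\times\C$.

\section{Tame sets}

\subsection{Main statements}
\begin{thm}\label{THMTAME}
Let $E$ be an infinite subset of $\C^n$ such that $N_E(T)=O(T^{2n})$ as $T\to+\infty$. Then $E$ is very tame. More precisely, for any enumeration $(v_k)_{k\geq1}$ of $E$, there is an automorphism with Jacobian 1 which sends each $v_k$ to $(k,0,\dots,0)$.
\end{thm}
If the points of $E$ are at mutual distances at least $\delta>0$, a comparison of volumes gives $N_E(T)\leq(1+2T/\delta)^{2n}$. This answers the question of Rosay and Rudin:
\begin{cor}
Every infinite uniformly separated subset of $\C^n$ is very tame. Every bijection between two such sets extends to an automorphism of $\C^n$ with Jacobian 1.
\end{cor}
The theorem also applies to large perturbations of lattices.
\begin{cor}
Let $\Gamma\neq\{0\}$ be a discrete subgroup of $\C^n$. Let $\sigma:\Gamma\to\C^n$ satisfy $|\sigma(v)-v|\leq\lambda|v|+K$, where $0\leq\lambda<1$ and $K\geq0$. Then $\sigma(\Gamma)$ is very tame.
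\end{cor}
Indeed, $|\sigma(v)|\geq(1-\lambda)|v|-K$. Theorem \ref{THMWINK} covers the case where the rank of $\Gamma$ is at most $2n-3$.

\subsection{A criterion for tameness}
The next lemma is due to Rosay and Rudin \cite{RR}. We include its short proof.
\begin{lem}\label{LEMPROPER}
Let $(v_k)_{k\geq1}$ be distinct points of $\C^n$ such that $|v_k'|\to+\infty$. There is an automorphism with Jacobian 1 which sends each $v_k$ to $(k,0,\dots,0)$.
\end{lem}
\begin{pf}
Recall that an entire function can take arbitrarily prescribed values on a discrete set. Let $p_1,p_2,\dots$ be the distinct values of $v_k'$. The set $S_i$ of the last coordinates of the points lying above $p_i$ is finite. Choose inductively $s_i\in\C$ such that the sets $S_i+s_i$ are pairwise disjoint and $S_i+s_i\subset\{|\zeta|>i\}$. Take an entire function $h$ with $h(p_i)=s_i$.

After the shear $(z',z_n+h(z'))$, the last coordinates $\zeta_k$ of our points are distinct and tend to infinity. A shear $(z'+g(z_n),z_n)$ now moves the $k$-th point to $(k,0,\dots,0,\zeta_k)$. We conclude with $(z',z_n-h_1(z_1))$, where $h_1(k)=\zeta_k$.
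\end{pf}
Winkelmann reaches the hypothesis of this lemma by a random linear change of coordinates. We keep this idea, and we add a nonlinear shear $z'-g(z_n)$. A tube of fixed radius around the graph of $g$ has infinite volume. So, if $g$ were chosen without regard to $E$, we would expect the tube to contain infinitely many points of $E$. Our map $g$ will be bounded outside a set of small area, and very large at the points of $E$ which are close to the $z_n$-axis.

\subsection{The building block}
Entire functions which are bounded outside a set of finite area are classical (see \cite{EE}). We need the following one. Set
$$\Omega=\{x+iy;\ x>-1,\ |y|<e^{-x}\}.$$
This open set has finite area. It contains $[0,+\infty)$ and the disk $\{|\zeta|<1/2\}$.
\begin{lem}\label{LEMBLOCK}
There is an entire function $\psi$ on $\C$ such that $|\psi(0)|\geq2$ and $|\psi|\leq1/2$ outside $\Omega$.
\end{lem}
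\begin{pf}
Let $p_0=1/40$, and $p_k=k$ for $k\geq1$. The function $\psi_0(\zeta)=4p_0/(p_0-\zeta)$ satisfies $\psi_0(0)=4$, and $|\psi_0|\leq1/4$ outside $\Omega$. The closed set
$$F_k=(\C\setminus\Omega)\cup\{|\zeta|\leq p_k/2\}$$
does not meet the segment $[p_k,p_{k+1}]$. Suppose that $\psi_k$ is a polynomial in $1/(\zeta-p_k)$. Runge's pole-pushing along this segment gives a polynomial $\psi_{k+1}$ in $1/(\zeta-p_{k+1})$ such that $|\psi_{k+1}-\psi_k|\leq2^{-k-3}$ on $F_k$. The sequence $(\psi_k)$ converges locally uniformly to an entire function $\psi$, and $|\psi-\psi_0|\leq1/4$ on $(\C\setminus\Omega)\cup\{0\}$.
\end{pf}

\subsection{Proof of theorem \ref{THMTAME}}
The differences of two points of $E$ lie on countably many complex lines through 0. After a rotation in $SU(n)$, we may assume that none of these lines is the $z_n$-axis. Then $v\mapsto v'$ is injective on $E$. Summing over dyadic shells, and using $2n-2>0$, we find $C_1>0$ such that
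\begin{equation}\label{EQSUM}
\sum_{v\in E,\ 1+|v|\leq T}\frac1{(1+|v|)^2}\leq C_1T^{2n-2}\quad\textrm{for all }T>0.
\end{equation}

\subsubsection{The blocks}
We split $E$ into
$$E_0=\{v\in E;\ |v'|<|v_n|/2\}\quad\textrm{and}\quad E_1=E\setminus E_0.$$
Let $a_1,a_2,\dots$ be the points of $E_0$ (this list may be finite or empty). Write $a_j=(a_j',\alpha_j)$ and $u_j=\alpha_j/|\alpha_j|$. For $w\in E_1$, we have $|w|\leq3|w'|$ and $w'\neq a_j'$. Since $E$ is discrete, there is for each $j$ a constant $c_j>0$ such that
\begin{equation}\label{EQCJ}
|w'-a_j'|\geq c_j(1+|w|)\quad\textrm{for all }w\in E_1.
\end{equation}
Choose $t_j\geq1$ so large that the set $\Omega_j=t_j^{-1}u_j\Omega$ satisfies
\begin{equation}\label{EQAREA}
\area(\Omega_j)\leq c_j^2\,2^{-2nj}.
\end{equation}
With $\psi$ given by lemma \ref{LEMBLOCK}, we set $\vphi_j(\zeta)=\psi(t_j\overline{u_j}\zeta)^j$. Then:
\begin{enumerate}[a)]
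\item $|\vphi_j(0)|\geq2^j$.
\item $|\vphi_j|\leq2^{-j}$ outside $\Omega_j$.
\item $\Omega_j\subset\{\zeta;\ \Re(\overline{u_j}\zeta)>-1\}$.
\end{enumerate}

\subsubsection{A random automorphism}
Let $\theta,\xi_1,\xi_2,\dots$ be independent random vectors, uniformly distributed in $\B_{n-1}$. We define
$$\ell_\theta(z)=z_n-\sum_{i=1}^{n-1}\theta_iz_i,\qquad g(\zeta)=\sum_j\vphi_j\big(\zeta-\ell_\theta(a_j)\big)\,\xi_j.$$
We have $\Re\big(\overline{u_j}\ell_\theta(a_j)\big)\geq|\alpha_j|/2$, and this tends to $+\infty$ if $E_0$ is infinite. By b) and c), on a given compact set, the $j$-th term of the series is bounded by $2^{-j}$ for all large $j$. Hence $g:\C\to\C^{n-1}$ is entire, and
$$\Phi(z)=\big(z'-g(\ell_\theta(z)),\ \ell_\theta(z)\big)$$
is an automorphism with Jacobian 1, being a composition of two shears.

Fix an integer $R\geq1$. For $v\in E$, let $A_v$ be the event $|v'-g(\ell_\theta(v))|\leq R$. We claim that
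\begin{equation}\label{EQBC}
\sum_{v\in E}\PP(A_v)<+\infty.
\end{equation}
Assume this for the moment. By the Borel--Cantelli lemma, almost surely, for every $R$ only finitely many $v\in E$ satisfy $|\Phi(v)'|\leq R$. Lemma \ref{LEMPROPER}, applied to the points $\Phi(v_k)$, then gives the theorem.

To prove (\ref{EQBC}), we set
$$Y_j(v)=\big|\vphi_j\big(\ell_\theta(v-a_j)\big)\big|,$$
which depends only on $\theta$. When $\theta$ and the $\xi_i$, $i\neq j$, are fixed, the event $A_v$ confines $\xi_j$ to a ball of radius $R/Y_j(v)$ of $\C^{n-1}$. Therefore, for every $j$ such that $Y_j(v)\neq0$,
\begin{equation}\label{EQCOND}
\PP(A_v\mid\theta)\leq\left(\frac R{Y_j(v)}\right)^{2n-2}.
\end{equation}

\subsubsection{The points of $E_0$}
By a), $Y_j(a_j)\geq2^j$. So (\ref{EQCOND}) gives $\PP(A_{a_j})\leq(2^{-j}R)^{2n-2}$, which is summable.

\subsubsection{The points of $E_1$}
We may discard finitely many points, and consider only those $w\in E_1$ with $|w|>12R+3$. If $A_w$ occurs, then
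$$\sum_jY_j(w)\geq|w'|-R\geq\frac{|w|}3-R>\frac{1+|w|}4.$$
Hence $Y_j(w)>2^{-j-2}(1+|w|)$ for some $j$. This lower bound exceeds $2^{-j}$. So, by b), the point $\ell_\theta(w-a_j)$ belongs to
$$\Omega_{j,w}=\big\{\zeta\in\Omega_j;\ 1+|w|\leq2^{j+2}|\vphi_j(\zeta)|\big\}.$$
The first coordinate of $\theta$ has density $\frac{n-1}\pi(1-|\zeta|^2)^{n-2}\leq n$ on the unit disk. By unitary invariance and (\ref{EQCJ}), the random variable $\ell_\theta(w-a_j)$ has a density, with respect to the area measure $dA$, which is bounded by
$$\frac n{|w'-a_j'|^2}\leq\frac n{c_j^2(1+|w|)^2}.$$
We apply (\ref{EQCOND}) on each of the events $\{\ell_\theta(w-a_j)\in\Omega_{j,w}\}$, which depend only on $\theta$. This yields
$$\PP(A_w)\leq\sum_j\frac n{c_j^2(1+|w|)^2}\int_{\Omega_{j,w}}\left(\frac R{|\vphi_j(\zeta)|}\right)^{2n-2}dA(\zeta).$$
We now sum over $w$ under the integral sign, and we use (\ref{EQSUM}) with $T=2^{j+2}|\vphi_j(\zeta)|$. The powers of $|\vphi_j(\zeta)|$ cancel, so that the size of the block inside $\Omega_j$ plays no role. With (\ref{EQAREA}), we obtain
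\begin{eqnarray*}
\sum_w\PP(A_w)&\leq&nC_1R^{2n-2}\sum_jc_j^{-2}\,2^{(j+2)(2n-2)}\area(\Omega_j)\\
&\leq&nC_1(4R)^{2n-2}\sum_j4^{-j}<+\infty.
\end{eqnarray*}
This proves (\ref{EQBC}), and theorem \ref{THMTAME}.\hfill$\blacksquare$

\section{Unavoidable sets}

\subsection{Main statements}
Theorem \ref{THMTAME} leads to a second question:
\begin{quote}
How thin can an unavoidable set be?
\end{quote}
It is enough to let the distances between the points decrease logarithmically.
\begin{thm}\label{THMUNAVOID}
There exist $c>0$ and an unavoidable set $E\subset\C^n$ such that
$$|v-w|\geq\frac c{\big(\log(2+|v|)\big)^{2+2/n}}\quad\textrm{for all distinct }v,w\in E.$$
In particular, $N_E(T)=O\big(T^{2n}(\log T)^{4n+4}\big)$.
\end{thm}
Such a set is infinite, since any finite set is contained in a tame one. Together with theorem \ref{THMTAME}, this determines the critical exponent.
\begin{cor}
For $\alpha>0$, the following assertions are equivalent:
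\begin{enumerate}[a)]
\item $\alpha\leq2n$.
\item Every infinite set $E\subset\C^n$ with $N_E(T)=O(T^\alpha)$ is very tame.
\item Every such set is tame.
\item Every such set is omitted by some nondegenerate map.
\end{enumerate}
\end{cor}
The proof of theorem \ref{THMUNAVOID} resembles in outline that of theorem \ref{THMAG}. We show that every nondegenerate map, suitably rescaled, belongs to infinitely many bounded families $\mcf_k$. We cut each $\mcf_k$ into finitely many cells, so that the ranges of the maps of one cell contain a common set. Finally, we choose a thin set which meets all these common sets.

In this section, $c$ and $C$ are positive constants which depend only on $n$, and which may change from line to line. We denote by $V$ the Lebesgue measure on $\C^n$, and we set
$$\Lambda(w)=1+\tfrac12\log(1+|w|^2),\qquad d\mu=\Lambda^{4n+4}\,dV.$$
The function $\Lambda$ is plurisubharmonic and 1-Lipschitz, and $\Lambda\geq1$.

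\subsection{Rescaling a nondegenerate map}
For an integer $k\geq1$, let $\mcf_k$ be the set of holomorphic maps $f:\B_n\to\C^n$ such that
$$\Lambda(f(0))\geq k,\qquad |f|\leq e^{8k}\textrm{ on }\B_n,\qquad|Jf|\geq k^{-n-1}\textrm{ on }\B_n.$$
The proof of the next lemma begins with a doubling argument, familiar from rescaling lemmas of Brody type \cite{BRODY}.
\begin{lem}\label{LEMRESCALE}
Let $F:\C^n\to\C^n$ be nondegenerate. For infinitely many $k$, there exist $z_0\in\C^n$ and $\rho>0$ such that $z\mapsto F(z_0+\rho z)$ belongs to $\mcf_k$.
\end{lem}
\begin{pf}
The continuous function $W=|JF|\cdot(\Lambda\circ F)$ is unbounded. Indeed, by Liouville's theorem, either $JF$ is unbounded, or $JF$ is a nonzero constant and $F$ is unbounded.

There are points $z_0$, with $q=W(z_0)$ arbitrarily large, such that
$$W\leq2q\textrm{ on the ball }B(z_0,h),\quad\textrm{where }h=q^{-1/(2n)}.$$
Otherwise, starting from a point where $W$ is large, we could build a sequence $(x_i)$ with $W(x_{i+1})>2W(x_i)$ and $|x_{i+1}-x_i|\leq W(x_i)^{-1/(2n)}$. This sequence would converge, and $W$ would be unbounded near its limit.

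Fix such a point $z_0$. Set $L=\Lambda(F(z_0))$ and $J=|JF(z_0)|=q/L$. On $B(z_0,h)$, we have $|JF|\leq2q=2LJ$. The Schwarz lemma gives there
$$|JF(z)-JF(z_0)|\leq4LJ\,\frac{|z-z_0|}h.$$
Let $\rho=h/(8L)$. On $B(z_0,\rho)$, we get $|JF|\geq J/2$, and therefore $\Lambda\circ F\leq4L$. So the map $f(z)=F(z_0+\rho z)$ satisfies on $\B_n$
$$|f|\leq e^{4L},\qquad|Jf|\geq\frac{\rho^nJ}2=\frac{q^{1/2}}{2\cdot8^nL^{n+1}}.$$
By Cauchy's estimates, $|Jf(0)|\leq Ce^{4nL}$. Hence $L\to+\infty$ as $q\to+\infty$. Let $k$ be the integer part of $L$. Since $k\leq L\leq2k$, we have $f\in\mcf_k$ as soon as $q$ is large.
\end{pf}

\subsection{Cutting the parameter space}
\begin{lem}\label{LEMCELLS}
For every large $k$, there is a family $\mca_k$ of compact subsets of $\C^n$ such that:
\begin{enumerate}[a)]
\item $\card\mca_k\leq\exp(Ck^{n+1})$.
\item $\mu(A)\geq ck^{n+2}$ for every $A\in\mca_k$.
\item For every $f\in\mcf_k$, the set $f(\B_n)$ contains a member of $\mca_k$.
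\end{enumerate}
\end{lem}
\begin{pf}
Set $H=e^{8k}$ and $d=12(2n+4)k$. Since $2^{12}>e^8$, we have $2^{-d}\leq H^{-2n-4}$. Let $\mcp_k$ be the set of polynomial maps $\C^n\to\C^n$ of degree at most $d$ whose coefficients belong to $2^{-d}(\Z+i\Z)$ and have modulus at most $Hn^d$. There are at most $n(d+1)^n$ coefficients, and at most $e^{Ck}$ choices for each of them. Hence $\card\mcp_k\leq\exp(Ck^{n+1})$.

Let $f\in\mcf_k$. Its homogeneous part of degree $j$ is bounded by $H|z|^j$. So its Taylor polynomial of degree $d$ approximates it within $H2^{-d}$ on $\{|z|\leq1/2\}$. By Cauchy's estimates on the polydisk of radius $n^{-1/2}$, the coefficients of this polynomial are bounded by $Hn^{d/2}$. Rounding them, we find $P\in\mcp_k$ such that, for $k$ large,
\begin{equation}\label{EQAPPROX}
|P-f|\leq\big(H+n(d+1)^n\big)2^{-d}\leq H^{-2n-2}\quad\textrm{on }\{|z|\leq1/2\}.
\end{equation}
Let $K=\{|z|\leq1/4\}$. We prove two properties of $P(K)$.
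\begin{enumerate}[1.]
\item \emph{$P(K)\subset f(\B_n)$.} The first and second derivatives of $f$ are bounded by $CH$ on $\{|z|\leq1/2\}$. Fix $z\in K$. For $k$ large, $|Jf(z)|\geq1/H$, and so
$$\|Df(z)^{-1}\|\leq\frac{\|Df(z)\|^{n-1}}{|Jf(z)|}\leq CH^n.$$
Consider the map
$$x\mapsto x-Df(z)^{-1}\big(f(x)-P(z)\big)$$
on the closed ball of center $z$ and radius $s=cH^{-n-1}$. If $c$ is small, its derivative has norm at most $1/2$ there. By (\ref{EQAPPROX}), it moves the center by at most $CH^{-n-2}$, which is less than $s/2$ for $k$ large. It is therefore a contraction of this ball into itself. Its fixed point $x$ satisfies $f(x)=P(z)$.

\item \emph{$\mu(P(K))\geq ck^{n+2}$.} By (\ref{EQAPPROX}) and Cauchy's estimates, $|JP-Jf|\leq CH^{n-1}H^{-2n-2}$ on $K$. Thus $|JP|\geq k^{-n-1}/2$ on $K$ for $k$ large. In particular, the solutions in $K$ of an equation $P(z)=w$ are isolated solutions. By B\'ezout's theorem, there are at most $d^n$ of them. The change of variables formula gives
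$$d^n\mu(P(K))\geq\int_K|JP|^2\,(\Lambda\circ P)^{4n+4}\,dV.$$
The function $(\Lambda\circ P)^{4n+4}$ is subharmonic, and $\Lambda(P(0))\geq k-1$. So the integral is at least $\frac14k^{-2n-2}(k-1)^{4n+4}V(K)$. Since $d\leq Ck$, the estimate follows.
\end{enumerate}
We take for $\mca_k$ the family of the sets $P(K)$, where $P\in\mcp_k$ satisfies (\ref{EQAPPROX}) for at least one $f\in\mcf_k$.
\end{pf}

\subsection{A thin random set}
We hit the members of $\mca_k$ with random points, as in the theory of $\varepsilon$-nets \cite{HW}. A standard thinning keeps the points apart. Let $\beta=2+2/n$, so that $2n\beta=4n+4$.
\begin{lem}\label{LEMRANDOM}
There is a random set $E\subset\C^n$ such that:
\begin{enumerate}[a)]
\item $|v-w|\geq c\Lambda(v)^{-\beta}$ for all distinct $v,w\in E$.
\item $\PP(E\cap A=\varnothing)\leq\exp(-c\mu(A))$ for every compact set $A$.
\end{enumerate}
\end{lem}
\begin{pf}
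Tile $\C^n$ by half-open unit cubes. Cut the cube of center $y$ into $m^{2n}$ equal cubes, where $m=\lceil\Lambda(y)^\beta\rceil$. We call these small cubes \emph{boxes}. Since $\Lambda\geq1$ is 1-Lipschitz, any box at distance at most 1 from a point $w$ has its side between $c\Lambda(w)^{-\beta}$ and $C\Lambda(w)^{-\beta}$.

Two distinct boxes are said to be \emph{neighbors} if their distance is less than the larger of their sides. Neighbors have comparable sides. By a comparison of volumes, each box has at most $D$ neighbors, where $D$ depends only on $n$.

For each box $Q$, we choose a uniformly distributed point $x_Q\in Q$ and we toss a fair coin, all these choices being independent. We put $x_Q$ in $E$ when the coin of $Q$ shows heads and the coins of all its neighbors show tails. Two points of $E$ never lie in neighboring boxes, which gives a).

For b), let $G_Q$ be the event $x_Q\in E\cap A$. Since $1/V(Q)\geq c\Lambda^{4n+4}$ on $Q$, we have
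$$\PP(G_Q)\geq2^{-D-1}\,\frac{V(A\cap Q)}{V(Q)}\geq c\mu(A\cap Q).$$
Color the boxes greedily with $D^2+1$ colors, so that two boxes of the same color are not neighbors and have no common neighbor. The events $G_Q$ of a given color are independent. For one of the colors, the sum of the $\mu(A\cap Q)$ is at least $\mu(A)/(D^2+1)$. Taking the product over the boxes of this color, we get
$$\PP(E\cap A=\varnothing)\leq\prod_Q\big(1-\PP(G_Q)\big)\leq\exp(-c\mu(A)).$$
\end{pf}

\subsection{Proof of theorem \ref{THMUNAVOID}}
Let $E$ be the random set of lemma \ref{LEMRANDOM}. By lemma \ref{LEMCELLS}, the probability that $E$ misses some member of $\mca_k$ is at most
$$\exp\big(Ck^{n+1}-ck^{n+2}\big).$$
This is summable in $k$. So we can fix a realization of $E$ which meets every member of $\mca_k$, for all large $k$.

Let $F$ be any nondegenerate map. By lemmas \ref{LEMRESCALE} and \ref{LEMCELLS}, $F(\C^n)$ contains a member of $\mca_k$ for infinitely many $k$. Hence $F(\C^n)$ meets $E$, and $E$ is unavoidable. The separation estimate is assertion a) of lemma \ref{LEMRANDOM}, since $\Lambda(v)\leq C\log(2+|v|)$. The bound on $N_E$ follows by a comparison of volumes.\hfill$\blacksquare$

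\section{Final remarks}
\subsection{}\label{SECOMEGA}
The exponent in theorem \ref{THMTAME} is optimal, but the hypothesis can be slightly weakened. There is a nondecreasing function $\omega$, tending to $+\infty$, such that every infinite set with $N_E(T)=O(T^{2n}\omega(T))$ is very tame.

Indeed, since $\Omega$ has finite area, we can choose a sequence $(T_m)$ increasing to $+\infty$ such that
$$\area\big\{\zeta\in\Omega;\ 2^{j+2}|\psi(\zeta)|^j\geq T_m\big\}\leq2^{-m}\quad\textrm{for all }j\leq m.$$
Set $\omega(T)=1+\card\{m;\ T_m\leq T\}$. Then $I_j=\int_\Omega\omega\big(2^{j+2}|\psi|^j\big)\,dA$ is finite for every $j$. In the proof of theorem \ref{THMTAME}, the right-hand side of (\ref{EQSUM}) is multiplied by $\omega(T)$. In the last estimate, $\area(\Omega_j)$ is then replaced by $t_j^{-2}I_j$, and it suffices to take $t_j$ larger.

\subsection{}
We do not know the exact order of growth at which tameness may be lost. It lies between $T^{2n}\omega(T)$, with $\omega$ as in \ref{SECOMEGA}, and $T^{2n}(\log T)^{4n+4}$. We have not tried to optimize the last exponent. Is every infinite set with $N_E(T)=O(T^{2n}\log T)$ tame?

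\begin{thebibliography}{99}

\bibitem{AG} E. Abakumov and J. Gordon, \emph{Common hypercyclic vectors for multiples of backward shift}, J. Funct. Anal. \textbf{200} (2003), 494--504.

\bibitem{BAYART} F. Bayart, \emph{Common hypercyclic vectors for composition operators}, J. Operator Theory \textbf{52} (2004), 353--370.

\bibitem{BRODY} R. Brody, \emph{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. \textbf{235} (1978), 213--219.

\bibitem{BUZZARD} G. T. Buzzard, \emph{Tame sets, dominating maps, and complex tori}, Trans. Amer. Math. Soc. \textbf{355} (2003), 2557--2568.

\bibitem{BL} G. T. Buzzard and S. S. Y. Lu, \emph{Algebraic surfaces holomorphically dominable by $\C^2$}, Invent. Math. \textbf{139} (2000), 617--659.

\bibitem{EE} A. Edrei and P. Erd\H{o}s, \emph{Entire functions bounded outside a finite area}, Acta Math. Hungar. \textbf{45} (1985), 367--376.

\bibitem{FORST} F. Forstneri\v{c}, \emph{Stein manifolds and holomorphic mappings}, second edition, Springer, 2017.

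\bibitem{GRUMAN} L. Gruman, \emph{L'image d'une application holomorphe}, Ann. Fac. Sci. Toulouse Math. (5) \textbf{12} (1991), 75--101.

\bibitem{HW} D. Haussler and E. Welzl, \emph{$\varepsilon$-nets and simplex range queries}, Discrete Comput. Geom. \textbf{2} (1987), 127--151.

\bibitem{RR} J.-P. Rosay and W. Rudin, \emph{Holomorphic maps from $\C^n$ to $\C^n$}, Trans. Amer. Math. Soc. \textbf{310} (1988), 47--86.

\bibitem{WINK} J. Winkelmann, \emph{On tameness and growth conditions}, Doc. Math. \textbf{13} (2008), 97--101.

\end{thebibliography}

\end{document}
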